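# Cusps of negatively curved Kähler manifolds are complex hyperbolic, with applications to $L^2$- and $L^p$-cohomology

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a complete Kähler manifold of finite volume and pinched negative sectional curvature. We prove that every end of $M$ is biholomorphic, by a bi-Lipschitz map, to a complex hyperbolic cusp. No condition on the pinching constants is needed. We deduce the $L^p$-cohomology of $M$ in every degree and for every $1<p<\infty$. The case $p=2$ proves a conjecture of Yeganefar.

## 1. Introduction

Throughout, $(M,g)$ is a connected, noncompact, complete Kähler manifold of complex dimension $m\ge2$. It has finite volume and sectional curvature $-b^2\le K\le -a^2<0$. We put $n=m-1$. Cohomology has complex coefficients unless stated otherwise, and
$$H^k_!(M)=\operatorname{Im}\big(H^k_c(M)\to H^k(M)\big).$$

### Previous results

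Siu and Yau [SY] proved that $M$ can be compactified to a normal complex space $\overline M$ by adding one point to each end. Lott [L] proved that the spaces $\mathcal H^k(M)$ of $L^2$ harmonic forms are finite dimensional.

Yeganefar [Y2], which we quote in its arXiv version, proved that
$$\mathcal H^k(M)\cong H^k(M)\quad(k<m-1),\qquad \mathcal H^k(M)\cong H^k_c(M)\quad (k>m+1).$$
He also obtained an injection $\mathcal H^{m-1}\to H^{m-1}$ and a surjection $H_c^{m+1}\to\mathcal H^{m+1}$. He conjectured that these are isomorphisms and that $\mathcal H^m\cong H^m_!$. For ball quotients this follows from Zucker's work [Z1]. Without the Kähler hypothesis it is false in general [Y1].

Bei and Piazza [BP] later computed the $L^2$ Dolbeault cohomology of $M$ in bidegrees $(m,q)$ and $(0,q)$. For $p\neq2$, there are results on $L^p$-cohomology under pinching conditions [Y3], and for arithmetic quotients when $p$ is large [Z2].

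### New results

We first recall the model ends (see [FHJ]). Let $N$ be a negative holomorphic line bundle on an $n$-dimensional abelian variety $A$, and let $N^\times$ be the complement of its zero section. Let a finite group $G$ act on $N$ by holomorphic bundle automorphisms covering automorphisms of $A$, and freely on $N^\times$.

Let $h:N\to[0,\infty)$ be the squared norm of a Hermitian metric such that $i\partial\bar\partial\log h$ is the pullback of a translation-invariant Kähler form $\omega_A$. It is unique up to a constant factor, hence $G$-invariant. On $\{0<h<1\}$ put
$$y=-\log h,\qquad \omega_0=-i\partial\bar\partial\log y .$$
The universal cover of this region is the Siegel domain $\{y=\operatorname{Im}\zeta-|z|^2>0\}\subset\mathbb C^n\times\mathbb C$, and $\omega_0$ lifts to its complex hyperbolic metric. We call $(\{y>y_0\}/G,\omega_0)$ a *complex hyperbolic cusp*. It is the quotient of a horoball by a lattice in $\mathrm{Heis}_{2n+1}\rtimes U(n)$.

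**Theorem A.** *Each end of $M$ has a neighbourhood biholomorphic to a complex hyperbolic cusp. Under this biholomorphism the Kähler form $\omega$ of $g$ satisfies $C^{-1}\omega_0\le\omega\le C\omega_0$ for some constant $C$.*

Let $\Omega_p(M)$ be the complex of $L^p$ forms whose distributional differential is in $L^p$. Let $H^k_p(M)$ be its cohomology. Let $\overline H^k_p(M)$ be the reduced cohomology, in which one divides by the closure of the exact forms. Put
$$\ell=\begin{cases}\lceil 2m/p\rceil,& p\ge2,\\ \lceil 2m/p\rceil-1,& p<2.\end{cases}$$
Call $p$ *critical* if $p\ne2$ and $2m/p$ is an integer. Let $\Sigma$ be the disjoint union of the cross-sections of the ends.

**Theorem B.** *Let $1<p<\infty$.*

1. *If $p$ is not critical, or if $k\ne\ell+1$, then*
$$H^k_p(M)=\overline H^k_p(M)\cong\begin{cases}H^k(M),&k<\ell,\\ H^k_!(M),&k=\ell,\\ H^k_c(M),&k>\ell.\end{cases}$$
2. *If $p$ is critical, then $\overline H_p^{\ell+1}(M)\cong H_!^{\ell+1}(M)$. The space $H_p^{\ell+1}(M)$ is infinite dimensional if and only if $H^\ell(\Sigma)\ne0$.*

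Since $\mathcal H^k(M)\cong\overline H^k_2(M)$, the case $p=2$ is Yeganefar's conjecture.

**Corollary.** *The space $\mathcal H^k(M)$ is isomorphic to $H^k(M)$ for $k<m$, to $H^m_!(M)$ for $k=m$, and to $H^k_c(M)$ for $k>m$. Thus it is the middle-perversity intersection cohomology of $\overline M$ in every degree.*

Theorem A rests on a characterization of cones over abelian varieties. The notation $U,D$ for a resolution and its exceptional divisor is fixed in §2.

**Theorem C.** *Let $(X,x)$ be a normal isolated singularity of dimension $m\ge2$. Assume that its link $L$ is aspherical with nilpotent fundamental group $\Gamma$.*

1. *$\Gamma$ is a lattice in the Heisenberg group of dimension $2m-1$, and $H^1(L)$ is pure of weight $1$.*
2. *Let a finite group $G$ act on $(X,x)$. Suppose that, for a $G$-equivariant good resolution,*
$$H^1(U,\mathcal O_U)\to H^1(D,\mathcal O_D)\quad\text{is injective.}\tag{$*$}$$
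*Then $(X,x)$ is $G$-equivariantly isomorphic to the germ obtained by contracting the zero section of a negative line bundle over an abelian variety, with $G$ acting by bundle automorphisms.*

For surfaces, such singularities are covered by Wagreich's classification [Wa]. The analogue of part 1 for Sasakian nilmanifolds is proved in [CDMY]. Kasuya [Ka] approached that result through Morgan's graded minimal models, and we borrow this idea. To my knowledge Theorems A and B are new, as is Theorem C for $m\geq 3$.

Sections 3 and 4 prove Theorem C. Section 5 shows that the curvature assumptions imply $(*)$. Section 6 proves Theorem A, and Section 7 proves Theorem B.

## 2. Standard facts on isolated singularities

Let $(X,x)$ be a normal isolated singularity of dimension $m\ge2$, with an action of a finite group $G$. The germ is algebraizable [Ar]. Embed it equivariantly in a unitary representation of $G$, with $x=0$, and let $V$ be its intersection with a small open ball. Then $V$ is Stein, and $V^*=V\setminus\{x\}\cong L\times(0,1)$.

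A *good resolution* $\pi:U\to V$ is a composition of blow-ups over $x$ such that $U$ is smooth and $D=\pi^{-1}(x)_{\rm red}=\sum D_i$ is a simple normal crossing divisor. Equivariant good resolutions exist [BM]. The divisor $D$ is connected and projective, and $H^*(U,\mathbb Z)=H^*(D,\mathbb Z)$. We identify $U^*=U\setminus D$ with $V^*$.

We use the following known results.

**(F1) Negativity lemma** [KM, Lemma 3.39]. If $Z=\sum k_iD_i$ has degree $\le0$ on every curve in $D$, then either $Z=0$ or all $k_i>0$. Also, there are integers $\nu_i>0$ such that $-\sum\nu_iD_i$ is $\pi$-ample.

**(F2) Weights of the link** [St, Na, DH]. The cohomology of $L$ carries a mixed Hodge structure. The weights of $H^k(L)$ lie in $[0,k]$ if $k\le m-1$, and are $\ge k+1$ if $k\ge m$. The group $H^{2m-1}(L)$ has weight $2m$. There is an exact sequence of mixed Hodge structures
$$0\to H^1(D)\to H^1(L)\to H^2(U,U^*),$$
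whose last term is pure of weight $2$.

**(F3) Weights on the minimal model** [DH, Mo]. The complex Sullivan minimal model of $L$ has an additional grading, by weight. This grading is additive under products, is preserved by $d$, and induces a splitting of the weight filtration on $H^*(L)$. Durfee and Hain construct a multiplicative mixed Hodge complex for $L$, and Morgan's theorem [Mo, §6] gives the grading; see also [CC, §3]. Simple connectivity is not required.

**(F4)** [St]. The natural map $H^1(D,\mathbb C)\to H^1(D,\mathcal O_D)$ is surjective, and its kernel is the Hodge subspace $F^1H^1(D)$.

**(F5)** $H^1_c(U,\mathcal O_U)=0$. Indeed, Grauert–Riemenschneider vanishing gives $H^j(U,K_U)=0$ for $j\ge1$. Since $m\ge 2$, Serre duality [Se] gives the claim.

## 3. Proof of Theorem C(1)

The group $\Gamma$ is finitely generated, torsion free and nilpotent. By Malcev's theorem it is a lattice in a simply connected nilpotent Lie group. The corresponding nilmanifold is homotopy equivalent to $L$, so it has dimension $2m-1$.

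Let $\mathfrak n$ be the complexified Lie algebra. By Nomizu's theorem [No], the Chevalley–Eilenberg complex $\Lambda\mathfrak n^*$ is the minimal model of $L$. Thus (F3) gives a Lie algebra grading $\mathfrak n=\bigoplus_w\mathfrak n_w$, where $\mathfrak n_w^*$ has weight $w$.

The algebra $\mathfrak n$ is generated by a graded complement of $[\mathfrak n,\mathfrak n]$, and this complement is dual to $H^1(L)$. Hence only weights $w\ge0$ occur. By (F2),
$$H^k(\mathfrak n)\text{ has weights }\le m-1\text{ if }k\le m-1,\text{ and }\ge m+1\text{ if }k\ge m. \tag{1}$$

**Step 1: $\mathfrak n_0=0$.** Put $d_0=\dim\mathfrak n_0$ and $\mathfrak n_+=\bigoplus_{w>0}\mathfrak n_w$. The Hochschild–Serre spectral sequence of the ideal $\mathfrak n_+$ splits by weight:
$$E_2^{i,j}=H^i\big(\mathfrak n_0,H^j(\mathfrak n_+)_w\big)\ \Longrightarrow\ H^{i+j}(\mathfrak n)_w .$$
The algebra $\mathfrak n_0$ acts by nilpotent operators on $Q=H^j(\mathfrak n_+)_w$. If $Q\ne0$, Engel's theorem shows that $H^0(\mathfrak n_0,Q)$ and $H^{d_0}(\mathfrak n_0,Q)\cong Q/\mathfrak n_0Q$ are both nonzero.

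Suppose $H^*(\mathfrak n_+)_w\ne0$. Let $j_-$ and $j_+$ be the least and greatest degrees in which it is nonzero. No nonzero differential enters or leaves the corners $(0,j_-)$ and $(d_0,j_+)$. Therefore
$$H^{j_-}(\mathfrak n)_w\ne0,\qquad H^{j_++d_0}(\mathfrak n)_w\ne0.\tag{2}$$

For $w=0$, (1) and (2) give $d_0\le m-1$. Hence $\dim\mathfrak n_+\ge m$. By Dixmier's theorem [Di], a nilpotent Lie algebra has nonzero cohomology in every degree from $0$ to its dimension. So we can choose $w$ with $H^{m-1}(\mathfrak n_+)_w\ne0$.

For this $w$ we have $j_-\le m-1\le j_+$. By (1), the first part of (2) gives $w\le m-1$. If $d_0>0$, the second part gives $w\ge m+1$, a contradiction. Thus $d_0=0$.

**Step 2: $\mathfrak n$ is Heisenberg.** The $2m-1$ weights of $\mathfrak n^*$ are now positive integers. Their sum is the weight of the top cohomology, which is $2m$. Hence
$$\mathfrak n^*=\mathfrak n_1^*\oplus\mathbb C\eta,\qquad\dim\mathfrak n_1^*=2n,$$
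with $\eta$ of weight $2$. Since $d$ preserves weights, $d\mathfrak n_1^*=0$ and $d\eta\in\Lambda^2\mathfrak n_1^*$.

Choose a basis $x_1,y_1,\dots,x_n,y_n$ of $\mathfrak n_1^*$ such that $d\eta=\sum_{j\le s}x_j\wedge y_j$. Suppose $s<n$. Then $\eta\wedge x_1\wedge\dots\wedge x_{n-1}$ is closed, of degree $m-1$ and weight $m$. It is not exact, because elements of degree $m-2$ have weight at most $m-1$. This contradicts (1).

So $s=n$, and $\mathfrak n$ is a Heisenberg algebra. The same then holds for its real form. Finally, $H^1(L)=\mathfrak n_1^*$ has weight $1$. ∎

## 4. Proof of Theorem C(2)

**Step 1: a holomorphic map to a torus.** By part 1 and (F2),
$$H^1(U)=H^1(D)\cong H^1(L)$$
is a pure Hodge structure of weight $1$ and dimension $2n$. By $(*)$ and (F4), the map $H^1(U,\mathbb C)\to H^1(U,\mathcal O_U)$ is surjective with kernel $F^1$. Thus $F^1$ consists exactly of the classes of closed holomorphic $1$-forms on $U$.

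Choose a $G$-stable space $P$ of such forms mapping isomorphically onto $F^1$. Since $H^1(U)=F^1\oplus\overline{F^1}$, the periods form a lattice in $P^*$. Integration therefore gives a holomorphic map
$$f:U\to A=P^*/(\text{periods})$$
to an $n$-dimensional compact complex torus. It induces an isomorphism on $H_1(\cdot,\mathbb Z)$ modulo torsion, and it is equivariant for an affine action of $G$ on $A$. Since $H^1(A,\mathbb C)\cong H^1(U,\mathbb C)$,
$$f^*:H^1(A,\mathcal O_A)\to H^1(U,\mathcal O_U)\quad\text{is surjective.}\tag{3}$$

**Step 2: a topological line bundle and a degree formula.** The map $f_*:\Gamma=\pi_1(U^*)\to\pi_1(A)\cong\mathbb Z^{2n}$ is onto. Since $\Gamma$ is a Heisenberg lattice, the kernel is its centre, which is infinite cyclic.

This central extension is realized by $N^\times\to A$ for some topological complex line bundle $N$. The class $\sigma=c_1(N)$ is, up to sign, the commutator form of $\Gamma$. In particular it is nondegenerate.

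Both $U^*$ and $N^\times$ are aspherical. By homotopy lifting, $f|_{U^*}$ lifts to a homotopy equivalence $U^*\to N^\times$. After multiplication by a positive function, this lift extends by zero to a continuous map of pairs
$$s:(U,U^*)\to(N,N^\times)$$
over $f$.

Let $\tau$ be the Thom class of $N$. The group $H^2(U,U^*;\mathbb Z)\cong H_{2n}(D,\mathbb Z)$ is free on the classes $[D_i]$. Write $s^*\tau=\sum k_i[D_i]$ and put $Z=\sum k_iD_i$. Then
$$c_1(\mathcal O_U(Z))=f^*\sigma\quad\text{in }H^2(U,\mathbb Z).\tag{4}$$

Let $\mu\in H^{2n}(A,\mathbb Z)$ be the orientation class. Let $\delta_i=\int_{D_i}f^*\mu\ge0$ be the degree of $f|_{D_i}$. The spaces $U$ and $N$ have no cohomology above degree $2m-2$. Hence, with integer coefficients,
$$H^{2m}(U,U^*)\cong H^{2m-1}(U^*),\qquad H^{2m}(N,N^\times)\cong H^{2m-1}(N^\times).$$
It follows that $s^*$ is an isomorphism on these groups. It sends the generator $\tau\cup\mu$ to a generator of $H^{2m}(U,U^*;\mathbb Z)\cong H_0(D,\mathbb Z)$. This says that $\sum k_i\delta_i=\pm1$. Replacing $N$ and $s$ by their complex conjugates if necessary, we have
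$$\sum_ik_i\delta_i=1.\tag{5}$$

**Step 3: $\sigma$ is a negative $(1,1)$-class.** By (5), some $\delta_i$ is positive. For this $i$, the pullback $H^2(A)\to H^2(D_i)$ is injective and preserves types. So (4) shows that $\sigma$ has type $(1,1)$.

Take any constant $(1,0)$-forms $\xi_1,\dots,\xi_{n-1}$ on $A$, and put $\Theta=\bigwedge_j(\sqrt{-1}\,\xi_j\wedge\bar\xi_j)$. If $n=1$, put $\Theta=1$. Define
$$q_{ij}=\int_{D_i}c_1(\mathcal O(D_j))\wedge f^*\Theta .$$
For $i\ne j$ we have $q_{ij}=q_{ji}=\int_{D_i\cap D_j}f^*\Theta\ge0$. By (F1), $\sum_jq_{ij}\nu_j\le0$ for every $i$. As in Zariski's lemma, for real numbers $t_i$ we get
$$\sum_{i,j}q_{ij}\nu_i\nu_jt_it_j=\sum_i\nu_it_i^2\sum_jq_{ij}\nu_j-\sum_{i<j}q_{ij}\nu_i\nu_j(t_i-t_j)^2\le0 .$$
Take $t_i=k_i/\nu_i$. By (4) and (5),
$$0\ge\sum_{i,j}k_ik_jq_{ij}=\sum_ik_i\int_{D_i}f^*(\sigma\wedge\Theta)=\int_A\sigma\wedge\Theta .$$
The $\xi_j$ were arbitrary, so the constant form representing $\sigma$ is negative semidefinite. It is nondegenerate, hence negative definite. Thus $A$ is an abelian variety, and $N$ can be given the structure of a negative holomorphic line bundle.

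By (4), $Z$ has degree $\le0$ on every curve in $D$. It is nonzero by (5), so (F1) gives $k_i\ge1$ for all $i$. After renumbering, (5) now forces
$$k_1=\delta_1=1,\qquad\delta_i=0\quad(i\ne1).\tag{6}$$
In particular, $f_1=f|_{D_1}:D_1\to A$ is birational.

**Step 4: an equivariant isomorphism of line bundles.** By (4), the bundle $\mathcal O(Z)\otimes f^*N^{-1}$ has zero integral Chern class. It therefore comes from $H^1(U,\mathcal O_U)$ through the exponential sequence. By (3), we can twist $N$ by an element of $\operatorname{Pic}^0(A)$ so that there is a holomorphic isomorphism
$$\theta:\mathcal O(Z)\to f^*N.$$

We now make $\theta$ equivariant. By the Gysin sequence, $\mathbb Q\sigma$ is the kernel of $H^2(A,\mathbb Q)\to H^2(U^*,\mathbb Q)$. Hence each $\gamma\in G$ sends $\sigma$ to $\pm\sigma$. The sign is $+$ because $\sigma$ is negative. By (4), $\gamma^*Z-Z$ has degree zero on all curves in $D$. Applying (F1) to it and to its negative gives $\gamma^*Z=Z$.

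Thus $G$ acts on $\mathcal O(Z)$ and fixes the canonical section $1_Z$. It preserves $D_1$ by (6). Since $f_{1*}\mathcal O_{D_1}=\mathcal O_A$, the map $\theta$ identifies $N$ with $f_{1*}(\mathcal O(Z)|_{D_1})$. This defines an action of $G$ on $N$ for which $\theta|_{D_1}$ is equivariant.

The average of $\theta$ over $G$ equals $u\theta$, where $u$ is holomorphic on $U$ and $u=1$ on $D_1$. Since $D$ is compact and connected, $u=1$ on $D$. After shrinking $V$ and replacing $\theta$ by its average, $\theta$ is an equivariant isomorphism.

**Step 5: the isomorphism of germs.** The section $\theta(1_Z)$ is an equivariant holomorphic map $\Phi:U\to N$ over $f$. The preimage of the zero section is exactly $D$. Let $(Y,o)$ be the normal cone obtained by contracting the zero section. Since $V$ is normal, $\Phi$ descends to a holomorphic map $\overline\Phi:V\to Y$ with $\overline\Phi^{-1}(o)=\{x\}$.

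Hence $\overline\Phi$ is a finite branched covering between suitable connected neighbourhoods of $x$ and $o$. The map $\Phi$ is then proper between the corresponding neighbourhoods of $D$ and of the zero section.

By (6), a general point of the zero section has exactly one preimage, and this preimage lies on $D_1$ only. There $d\Phi$ is invertible, since $f_1$ is a local biholomorphism and $k_1=1$. By properness, all nearby points of $N$ also have exactly one preimage. So $\overline\Phi$ has degree one. A finite bimeromorphic map onto a normal space is an isomorphism. ∎

## 5. Curvature bounds imply $(*)$

We keep the notation of §2. The letters $c,C$ denote positive constants, which may change from line to line.

**Proposition 1.** *Suppose that $V^*$ carries a Kähler form $\omega$ and a smooth function $r\ge0$ such that:*

- *the holomorphic sectional curvature is $\le-c$, and $\operatorname{Ric}(\omega)\ge-C\omega$;*
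- *$r\to\infty$ at $x$, $\ |dr|_\omega\le C$, and $-i\partial\bar\partial r\ge c\,\omega$.*

*Then $(*)$ holds for every good resolution.*

*Proof.* A class in the kernel of $H^1(U,\mathcal O_U)\to H^1(D,\mathcal O_D)$ comes from $H^1(U,\mathcal O(-D))$. So it is represented by a smooth $\bar\partial$-closed $(0,1)$-form $v$ that is locally a smooth form times a defining equation of $D$.

Let $V'\Subset V$ be cut out by a smaller ball, of radius $\varepsilon$, and put $U'=\pi^{-1}(V')$. Both $H^1(U,\mathcal O)$ and $H^1(U',\mathcal O)$ equal $(R^1\pi_*\mathcal O)_x$. It is therefore enough to show that $v$ is $\bar\partial$-exact on $U'$.

We claim that, for every $\lambda>0$,
$$\int_{U'\setminus D}|v|_\omega^2\,e^{\lambda r}\,\omega^m<\infty.\tag{7}$$
Near a point of $D$, choose a coordinate polydisc $\Delta^m\subset U$ in which $D=\{z_1\cdots z_l=0\}$. Let $\omega_P$ be the product Poincaré metric on $(\Delta^*)^l\times\Delta^{m-l}$. Apply the Ahlfors–Schwarz lemma to the coordinate discs and punctured discs. It bounds the diagonal coefficients of $\omega$ by a constant times those of $\omega_P$. Hence $\omega\le C\omega_P$.

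In particular, $r$ is Lipschitz for $\omega_P$. On the polydisc of radius $1/3$ this gives
$$e^{\lambda r}\le C\prod_{j\le l}\big|\log|z_j|\big|^{C}.$$
Smooth forms on $U$ are bounded for $\omega_P$ on this smaller polydisc. Since $i\bar v\wedge v$ is a nonnegative $(1,1)$-form,
$$|v|^2_\omega\,\omega^m=m\,i\bar v\wedge v\wedge\omega^{m-1}\le C\,i\bar v\wedge v\wedge\omega_P^{m-1}\le C|z_1\cdots z_l|^2\omega_P^m\le C\,dV_{\rm eucl}.$$
Powers of logarithms are integrable and $D$ is compact, so (7) follows.

We now use the $L^2$ existence theorem of Hörmander and Demailly [De, Théorème 4.1], applied to $(m,1)$-forms with values in the anticanonical bundle. It says the following. Suppose a manifold admits some complete Kähler metric, and let $\omega$ be any Kähler form on it with $\operatorname{Ric}(\omega)+i\partial\bar\partial\varphi\ge\omega$. Then every $\bar\partial$-closed $(0,1)$-form in $L^2(e^{-\varphi}\omega^m)$ is $\bar\partial$-exact.

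The manifold $U'\setminus D=V'\setminus\{x\}$ carries the complete Kähler metric $\omega-i\partial\bar\partial\log(\varepsilon^2-\|z\|^2)$, where $z$ denotes the ambient coordinates. The weight $\varphi=-\lambda r$ satisfies the curvature condition for large $\lambda$. By (7), there is a function $u$ on $U'\setminus D$, necessarily smooth, with $\bar\partial u=v$.

Choose $\chi\in C_c^\infty(U')$ equal to $1$ near $D$. Then $v-\bar\partial((1-\chi)u)$ is smooth, $\bar\partial$-closed and compactly supported in $U'$. It is $\bar\partial$-exact by (F5). Hence $v$ is $\bar\partial$-exact on $U'$. ∎

## 6. Proof of Theorem A

We need a local form of Yau's Schwarz lemma [Ya].

**Lemma 2.** *Let $\omega_1,\omega_2$ be Kähler forms on $V^*$. Suppose that $\omega_1$ has Ricci curvature bounded below, and that $\omega_2$ has bisectional curvature bounded above by a negative constant. Suppose there is a smooth function $\rho$, tending to $\infty$ at $x$, with bounded gradient and Laplacian for $\omega_1$, such that $\{|\rho-s|\le1\}$ is compact for all large $s$. Then $\omega_2\le C\omega_1$ near $x$.*

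*Proof.* Put $u=\operatorname{tr}_{\omega_1}\omega_2$ and $\Delta=\operatorname{tr}_{\omega_1}i\partial\bar\partial$. The Chern–Lu inequality gives $\Delta\log u\ge cu-C$.

On $\{|\rho-s|\le1\}$ put $\chi=1-(\rho-s)^2$. The function $\chi^2u$ attains its maximum at a point where $\chi>0$. At that point
$$0\ge\Delta\log u+2\Delta\log\chi\ge cu-C\chi^{-2},$$
with constants independent of $s$. So $\chi^2u\le C/c$ on the whole set, and in particular $u\le C/c$ on $\{\rho=s\}$. ∎

*Proof of Theorem A.* By [E, HI], $M$ has finitely many ends. Each has a neighbourhood $E=\Gamma_E\backslash B$, where $B$ is a horoball in the universal cover. The group $\Gamma_E$ is virtually nilpotent and acts cocompactly on the horospheres.

The distance $r$ from $\partial E$ is a Busemann function, up to sign. It is of class $C^2$, it has $|dr|=1$, and
$$a(g-dr^2)\le-\operatorname{Hess}r\le b(g-dr^2).$$
Since $g$ is Kähler, it follows that $c\,\omega\le-i\partial\bar\partial r\le C\omega$. We approximate $r$ in the strong $C^2$ topology and add a constant. This gives a smooth function $r\ge0$, with bounded gradient, that satisfies the same kind of bounds on $i\partial\bar\partial r$.

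By [SY], adding one point to $E$ gives a normal complex space. Choose a nilpotent normal subgroup $\Gamma\subset\Gamma_E$ of finite index, and put $G=\Gamma_E/\Gamma$ and $\widehat E=\Gamma\backslash B$. By the Grauert–Remmert extension theorem, the covering $\widehat E\to E$ extends to a finite normal branched covering with an action of $G$. The preimages in $\widehat E$ of smaller cusp neighbourhoods are connected. Hence the covering space is $X=\widehat E\cup\{x\}$, with a single added point.

The smaller cusp neighbourhoods and the punctured conical neighbourhoods of $x$ are two cofinal systems. Within each system the inclusions are homotopy equivalences. So the link of $(X,x)$ is homotopy equivalent to $\widehat E$, which is a $K(\Gamma,1)$.

The pullbacks of $\omega$ and $r$ satisfy the hypotheses of Proposition 1, so $(*)$ holds. By Theorem C, a punctured neighbourhood of $x$ is equivariantly biholomorphic to a punctured neighbourhood of the zero section in a negative line bundle $N$ over an abelian variety. The action of $G$ is free there. It commutes with scaling, so it is free on $N^\times$.

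Both $\omega$ and $\omega_0$ have pinched negative sectional curvature. Their Ricci curvatures are therefore bounded. Their bisectional curvatures are bounded above by negative constants, by the Kähler identity
$$R(\xi,J\xi,J\xi',\xi')=R(\xi,\xi',\xi',\xi)+R(\xi,J\xi',J\xi',\xi).$$
Apply Lemma 2 to $(\omega,\omega_0)$ with $\rho=r$, and to $(\omega_0,\omega)$ with $\rho=\log y$. This gives $C^{-1}\omega_0\le\omega\le C\omega_0$ on $\{y>y_0\}$ for large $y_0$. Dividing by $G$ proves the theorem. ∎

**Corollary 3.**

1. *Every cusp group of $M$ is isomorphic to a lattice in $\mathrm{Heis}_{2m-1}\rtimes U(m-1)$.*
2. *$M$ has a compactification as a complex orbifold whose boundary is a disjoint union of finite quotients of abelian varieties.*
3. *On each end, the complete Kähler–Einstein metric of $M$ converges to a complex hyperbolic metric at a rate doubly exponential in the distance.*

*Proof.* Part 1 is immediate. For part 2, add $A/G$ to each cusp.

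For part 3, a complete Kähler–Einstein metric with Einstein constant $-1$ exists by Wu and Yau [WY], since the holomorphic sectional curvature is negatively pinched. Fu, Hein and Jiang [FHJ] proved that any such metric near the zero section in $N^\times$, complete towards the zero section, equals $(m+1)\omega_0+O(e^{-c\sqrt y})$ for a suitable normalization of $h$. By Theorem A this applies on a finite cover of each end. ∎

## 7. Proof of Theorem B

The complex $\Omega_p$ depends only on the bi-Lipschitz class of the metric. By Theorem A we may therefore compute on the model cusps. The method, reduction to invariant forms, follows Zucker's treatment of $p=2$ [Z1].

### 7.1. The cohomology of a cusp

Let $S\subset N$ be the unit circle bundle, and let $\eta$ be its connection form, with $d\eta=\omega_A$. We have $\omega_0=\omega_A/y+i\partial y\wedge\bar\partial y/y^2$. With $y=e^{2t}$, the metric is therefore uniformly equivalent to
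$$dt^2+e^{-2t}g_A+e^{-4t}\eta^2\qquad\text{on }\mathcal C=(T,\infty)\times S .$$
Its volume density is a constant multiple of $e^{-2mt}$.

Let $\mathcal A$ be the algebra generated by $\eta$ and the constant forms on $A$. Give constant $1$-forms weight $1$, and give $\eta$ weight $2$. Then $\mathcal A=\bigoplus_w\mathcal A_w$ as a complex with an action of $G$. A form in $\mathcal A_w$ has pointwise norm equal to a constant times $e^{wt}$.

By the Gysin sequence, $\mathcal A$ computes $H^*(S)$. On constant forms on $A$, multiplication by $\omega_A$ is injective in degrees $\le n-1$, and surjective onto degrees $\ge n+1$. Hence $H^k(\mathcal A)$ is concentrated in the single weight
$$w(k)=\begin{cases}k,&k\le m-1,\\ k+1,&k\ge m.\end{cases}$$
The integer $\ell$ is the least $k$ with $w(k)\ge2m/p$. The exponent $p$ is critical exactly when $w(\ell)=2m/p$.

**Lemma 4.** *Let $I\subset\Omega_p(\mathcal C)$ be the subcomplex of forms $\phi(t)+dt\wedge\psi(t)$, with $\phi$ and $\psi$ valued in $\mathcal A$. The inclusion of $I$ is a quasi-isomorphism.*

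*Proof.* Suppose that a circle $\mathbb R/\mathbb Z$ acts by isometries $R_s$, with bounded generator $\xi$, and preserves a weight function. The operator
$$\int_0^1\!\!\int_0^s\iota_\xi R_{s'}^*\,ds'\,ds$$
is bounded on the weighted $L^p$ complex. By Cartan's formula it is a homotopy between the identity and averaging. So the invariant forms compute the same cohomology. By iteration, this also holds for tori.

Apply this first to the circle action on $S$. An invariant form is $\alpha+\eta\wedge\beta$, where $\alpha$ and $\beta$ are forms on $W=(T,\infty)\times A$. We give $W$ the metric $dt^2+e^{-2t}g_A$. Then
$$d(\alpha+\eta\wedge\beta)=d\alpha+\omega_A\wedge\beta-\eta\wedge d\beta,\qquad|\omega_A\wedge\beta|\le C|\eta\wedge\beta| .$$
So, with the second argument denoting the weight of the measure, there is an exact sequence of complexes
$$0\to\Omega_p(W,e^{-2t})\to\Omega_p(\mathcal C)^{S^1}\to\Omega_p(W,e^{(2p-2)t})[-1]\to0 .$$
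The complex $I$ lies in the same sequence, with the outer terms replaced by their translation-invariant subcomplexes. These inclusions are quasi-isomorphisms, by averaging over $A$. The five lemma completes the proof. ∎

Put $L^p_w=L^p\big((T,\infty),e^{(pw-2m)t}dt\big)$. Let $\mathcal K_w$ be the two-term complex
$$\{u\in L^p_w:u'\in L^p_w\}\xrightarrow{\ d\ }L^p_w\,dt .$$
Then $I=\bigoplus_w\mathcal K_w\otimes\mathcal A_w$. Taking $G$-invariants is exact, so
$$H^k_p(\mathcal C/G)=\Big(H^0(\mathcal K_{w(k)})\otimes H^k(S/G)\Big)\oplus\Big(H^1(\mathcal K_{w(k-1)})\otimes H^{k-1}(S/G)\Big).\tag{8}$$

Put $\lambda=w-2m/p$. Multiplication by $e^{\lambda t}$ identifies $\mathcal K_w$ with the operator $\frac d{dt}-\lambda:W^{1,p}\to L^p$ on $(T,\infty)$. Its cohomology is as follows.

- $H^0(\mathcal K_w)$ consists of the constants if $\lambda<0$, and is zero if $\lambda\ge0$.
- $H^1(\mathcal K_w)=0$ if $\lambda\ne0$. By Young's inequality, a bounded right inverse is $v\mapsto\int_T^te^{\lambda(t-s)}v(s)\,ds$ for $\lambda<0$, and $v\mapsto-\int_t^\infty e^{\lambda(t-s)}v(s)\,ds$ for $\lambda>0$.
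- $H^1(\mathcal K_w)$ is infinite dimensional if $\lambda=0$. Indeed, $d/dt$ is injective, and dilated bump functions show that it is not bounded below. Its range is thus not closed, so it has infinite codimension.

In all cases, increasing $T$ induces isomorphisms on these groups.

Let $H_p^k(\infty)$ be the cohomology of the complex $\Omega_p(\infty)$ of germs at infinity of elements of $\Omega_p(M)$. Summing (8) over the ends, we obtain:

**(a)** For $k<\ell$, the natural map $H^k_p(\infty)\to H^k(\Sigma)$ is an isomorphism.

**(b)** For $k\ge\ell$, we have $H^k_p(\infty)=0$, unless $p$ is critical and $k=\ell+1$.

**(c)** If $p$ is critical, then $H_p^{\ell+1}(\infty)=H^1(\mathcal K_{2m/p})\otimes H^\ell(\Sigma)$. It is spanned by the classes of forms $u(t)\,dt\wedge\beta$ on individual ends, with $u\in L^p(T,\infty)$ and $\beta\in\mathcal A_{2m/p}^G$ closed of degree $\ell$. These classes map to zero in $H^{\ell+1}(\Sigma)$.

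### 7.2. The global computation

By the local Poincaré lemma, the compactly supported elements of $\Omega_p(M)$ compute $H_c^*(M)$. The quotient of $\Omega_p(M)$ by this subcomplex is $\Omega_p(\infty)$. Comparing with the complex of locally $L^p$ forms gives a commutative diagram with exact rows:
$$\begin{array}{ccccccccc}
H_p^{k-1}(\infty)&\to&H^k_c(M)&\to&H^k_p(M)&\to&H^k_p(\infty)&\to&H_c^{k+1}(M)\\
\downarrow&&\|&&\downarrow&&\downarrow&&\|\\
H^{k-1}(\Sigma)&\to&H^k_c(M)&\to&H^k(M)&\to&H^k(\Sigma)&\to&H_c^{k+1}(M).
\end{array}$$

If $k<\ell$, then (a) and the five lemma give $H^k_p(M)\cong H^k(M)$.

If $k=\ell$, then (a) and (b) identify $H^\ell_p(M)$ with the cokernel of $H^{\ell-1}(\Sigma)\to H_c^\ell(M)$. This cokernel is $H^\ell_!(M)$.

If $k>\ell$, the first and fourth vertical arrows vanish, by (b) and (c). So there is an exact sequence
$$0\to H^k_c(M)\to H^k_p(M)\to H^k_p(\infty)\to0.\tag{9}$$

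When $H^k_p(M)$ is finite dimensional, the exact forms are a closed subspace, so $H_p^k(M)=\overline H^k_p(M)$. This proves part 1. Together with (c), the sequence (9) also proves the last assertion of part 2.

It remains to compute $\overline H_p^{\ell+1}(M)$ for critical $p$. Extend the forms in (c) by zero to $M$. They remain closed, and
$$\|u\,dt\wedge\beta\|_{L^p(M)}\le C_\beta\|u\|_{L^p(T,\infty)}.$$
By (9), their classes and $H_c^{\ell+1}(M)$ span $H_p^{\ell+1}(M)$. Approximating $u$ by compactly supported functions shows that
$$j:H_c^{\ell+1}(M)\to\overline H_p^{\ell+1}(M)$$
has dense image. Its source is finite dimensional, so $j$ is onto.

The coboundary of $[\beta]\in H^\ell(\Sigma)$ is represented by $u_s\,dt\wedge\beta$, where $u_s=s^{-1}\mathbf 1_{[T,T+s]}$ and $s>0$ is arbitrary. Since $p>1$, we have $\|u_s\|_{L^p}\to0$ as $s\to\infty$. Thus $j$ vanishes on the kernel of $H_c^{\ell+1}(M)\to H^{\ell+1}(M)$.

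Conversely, an $L^p$ limit of exact forms pairs to zero with every closed, smooth, compactly supported form. By Poincaré duality its class in $H^{\ell+1}(M)$ is zero. So $j$ has the same kernel as $H_c^{\ell+1}(M)\to H^{\ell+1}(M)$, and $\overline H^{\ell+1}_p(M)\cong H_!^{\ell+1}(M)$. ∎

## References

[Ar] M. Artin, *Algebraic approximation of structures over complete local rings*, Publ. Math. IHÉS 36 (1969).

[BM] E. Bierstone, P. Milman, *Canonical desingularization in characteristic zero by blowing up the maximum strata of a local invariant*, Invent. Math. 128 (1997).

[BP] F. Bei, P. Piazza, *On the $L^2$-$\bar\partial$-cohomology of certain complete Kähler metrics*, arXiv:1509.06174.

[CC] D. Chataur, J. Cirici, *Mixed Hodge structures on the intersection homotopy type of complex varieties with isolated singularities*, arXiv:1603.09125.

[CDMY] B. Cappelletti-Montano, A. De Nicola, J. C. Marrero, I. Yudin, *Sasakian nilmanifolds*, Int. Math. Res. Not. (2015).

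[De] J.-P. Demailly, *Estimations $L^2$ pour l'opérateur $\bar\partial$ d'un fibré vectoriel holomorphe semi-positif au-dessus d'une variété kählérienne complète*, Ann. Sci. ÉNS 15 (1982).

[DH] A. Durfee, R. Hain, *Mixed Hodge structures on the homotopy of links*, Math. Ann. 280 (1988).

[Di] J. Dixmier, *Cohomologie des algèbres de Lie nilpotentes*, Acta Sci. Math. Szeged 16 (1955).

[E] P. Eberlein, *Lattices in spaces of nonpositive curvature*, Ann. of Math. 111 (1980).

[FHJ] X. Fu, H.-J. Hein, X. Jiang, *Asymptotics of Kähler–Einstein metrics on complex hyperbolic cusps*, arXiv:2108.13390.

[HI] E. Heintze, H.-C. Im Hof, *Geometry of horospheres*, J. Differential Geom. 12 (1977).

[Ka] H. Kasuya, *Mixed Hodge structures and Sullivan's minimal models of Sasakian manifolds*, arXiv:1412.5825.

[KM] J. Kollár, S. Mori, *Birational Geometry of Algebraic Varieties*, Cambridge Univ. Press, 1998.

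[L] J. Lott, *On the spectrum of a finite-volume negatively-curved manifold*, Amer. J. Math. 123 (2001).

[Mo] J. Morgan, *The algebraic topology of smooth algebraic varieties*, Publ. Math. IHÉS 48 (1978); correction, 64 (1986).

[Na] V. Navarro Aznar, *Sur la théorie de Hodge des variétés algébriques à singularités isolées*, Astérisque 130 (1985).

[No] K. Nomizu, *On the cohomology of compact homogeneous spaces of nilpotent Lie groups*, Ann. of Math. 59 (1954).

[Se] J.-P. Serre, *Un théorème de dualité*, Comment. Math. Helv. 29 (1955).

[St] J. Steenbrink, *Mixed Hodge structures associated with isolated singularities*, Proc. Sympos. Pure Math. 40, Part 2 (1983).

[SY] Y.-T. Siu, S.-T. Yau, *Compactification of negatively curved complete Kähler manifolds of finite volume*, Ann. of Math. Studies 102 (1982).

[Wa] P. Wagreich, *Singularities of complex surfaces with solvable local fundamental group*, Topology 11 (1972).

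[WY] D. Wu, S.-T. Yau, *Invariant metrics on negatively pinched complete Kähler manifolds*, J. Amer. Math. Soc. 33 (2020).

[Ya] S.-T. Yau, *A general Schwarz lemma for Kähler manifolds*, Amer. J. Math. 100 (1978).

[Y1] N. Yeganefar, *Sur la $L^2$-cohomologie des variétés à courbure négative*, Duke Math. J. 122 (2004).

[Y2] N. Yeganefar, *$L^2$-cohomology of negatively curved Kähler manifolds of finite volume*, arXiv:math/0402056.

[Y3] N. Yeganefar, *$L^p$-cohomology of negatively curved manifolds*, Ark. Mat. 43 (2005).

[Z1] S. Zucker, *$L_2$ cohomology of warped products and arithmetic groups*, Invent. Math. 70 (1982).

[Z2] S. Zucker, *On the reductive Borel–Serre compactification: $L^p$-cohomology of arithmetic groups (for large $p$)*, arXiv:0704.1335.
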